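\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\newtheorem{pr}[tw]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\name}{\mathsf{b}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\omu}{\overline{\mu}}
\newcommand{\vep}{\varepsilon}

\title{Embeddability into flows and existence of roots are complete analytic, even for K-automorphisms}
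\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reduce the isomorphism problem of ergodic theory to the problem of embedding an automorphism into a measurable flow. To each pair of ergodic automorphisms we assign, in a continuous way, a K-automorphism of prescribed entropy which embeds into a flow if the two are isomorphic and has no roots otherwise. In particular, embeddability and the existence of a root of a given order are complete analytic properties, so neither has a Borel criterion. The main tool is a construction which turns zero entropy automorphisms into K-automorphisms and which preserves and reflects isomorphism, the factor relation, roots and embeddability. It also shows that the isomorphism problem for K-automorphisms is as hard as the one for all automorphisms. Finally, we prove that embeddability has no Borel criterion among ergodic rotations or among mixing 2-fold simple automorphisms, and that uniqueness of the embedding is a complete coanalytic property.
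\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Embeddability}

An automorphism of a standard probability space is \emph{embeddable} if it is the time-one map of a measurable, measure-preserving flow. The questions of which automorphisms are embeddable, and which have roots, go back to Halmos~\cite{Ha42,Ha56}. For ergodic automorphisms with discrete spectrum both can be restated in terms of the group of eigenvalues. In the weakly mixing case progress has come mostly through examples. There are automorphisms without roots which are weakly mixing (Chacon~\cite{Ch}) and mixing (Ornstein~\cite{Or72}). Ornstein~\cite{Or73b} found a K-automorphism without a square root, and Clark~\cite{Cl} one without any roots. On the positive side, Bernoulli shifts are embeddable~\cite{Or70}. A generic automorphism has roots of all orders~\cite{Ki}, is embeddable~\cite{RS}, and in fact has many embeddings~\cite{SE}.

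Ku\l aga-Przymus~\cite{KP} studied these questions by means of self-joinings. She proved that the embedding is unique for time-one maps of flows with minimal self-joinings or with Ratner's property, and that it need not be unique for 2-fold simple flows. She also named the search for a necessary and sufficient condition for embeddability as the main open problem of the area. This is the problem we address.

\subsection{Complexity of ergodic properties}

Let $\Aut$ be the Polish group of automorphisms of $[0,1]$ with Lebesgue measure. Ergodicity, mixing, the K-property and the value of the entropy can all be decided by a countable procedure from the measures of countably many sets. In other words, they define Borel subsets of $\Aut$. The definition of embeddability quantifies over all flows, so it only shows that the embeddable automorphisms form an analytic set. A criterion of the kind available for the properties above would make this set Borel. A \emph{complete analytic} set is an analytic set to which all analytic sets can be reduced. Such a set is never Borel.

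This point of view is well established for the isomorphism problem. Hjorth~\cite{Hj} proved that the isomorphism relation on $\Aut$ is not Borel and is not classifiable by countable structures (see also~\cite{FW}). Foreman, Rudolph and Weiss~\cite{FRW} showed that its restriction to ergodic automorphisms is complete analytic, and Gerber and Kunde~\cite{GK} did the same for K-automorphisms. As for roots, Thornton conjectured that the set of squares in $\Aut$ is complete analytic~\cite[Problem~43]{B+}.\footnote{The recent preprint of Carroy and Melleray~\cite{CM} appears to deal with sets of powers in Polish groups. We were not able to consult its full text, and we claim no priority for statements about roots in the whole group $\Aut$.}

\subsection{Motivation and results}

Throughout, we fix $h_0\in(0,\infty]$ and denote by $\cK\subset\Aut$ the set of K-automorphisms of entropy $h_0$.

\subsubsection{Flows and roots}

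Our first result says that recognizing embeddable automorphisms is at least as hard as solving the isomorphism problem. This remains so if we only have to tell embeddable K-automorphisms from those which have no roots at all.

\begin{tw}\label{main1}
There is a continuous map which assigns to each pair $(A_0,A_1)$ of ergodic elements of $\Aut$ an automorphism $T\in\cK$ such that:
\begin{enumerate}[(i)]
\item if $A_0$ and $A_1$ are isomorphic then $T$ is embeddable;
\item if they are not isomorphic then $T$ has no root of any order $k\geq2$.
\end{enumerate}
\end{tw}

\begin{wn}\label{cor1}
Let $\mathcal C$ be a Borel set with $\cK\subset\mathcal C\subset\Aut$, for example $\cK$ itself or the set of mixing, of weakly mixing, of ergodic or of all automorphisms. Then the sets
$$
\{T\in\mathcal C\colon T\text{ is embeddable}\},\qquad \{T\in\mathcal C\colon T\text{ has a root of order }k\}\quad(k\geq2)
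$$
are complete analytic. Moreover, every Borel set which contains all embeddable elements of $\cK$ contains an element of $\cK$ without roots.
\end{wn}

\subsubsection{From zero entropy to the K-property}

Theorem~\ref{main1} comes from a general transfer principle. A \emph{rate} is a function $v\colon\N\to[1,\infty)$ with $v(N)/N\to0$. We call an automorphism $S$, not necessarily ergodic, \emph{$v$-slow} if the finite partitions $Q$ satisfying
\begin{equation}\label{slow}
H\Big(\bigvee_{t=0}^{N-1}S^{-t}Q\Big)=O(v(N))
\end{equation}
generate the whole $\sigma$-algebra. Any countably many functions which are $o(N)$ are $O(v(N))$ for a common rate. Hence, given countably many automorphisms of zero entropy, there is a rate $v$ for which they are all $v$-slow.

Once $v$ is fixed, a pair $(R,S)$ of commuting automorphisms of a standard probability space is called \emph{admissible} if $S$ is $v$-slow. Nothing else is assumed about $R$. A factor map between pairs is a measure-preserving map $g$ with $gR=R'g$ and $gS=S'g$. We write $C(T)$ for the centralizer of $T$.

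\begin{tw}\label{main2}
Fix a rate $v$. To each admissible pair $(R,S)$ one can assign a K-automorphism $K(R,S)$ of entropy $h_0$, depending continuously on $(R,S)$ when the underlying space is fixed, so that the following hold.
\begin{enumerate}[(i)]
\item Each factor map $g\colon(R,S)\to(R',S')$ induces a factor map $\widetilde g\colon K(R,S)\to K(R',S')$. Each factor map $W\colon K(R,S)\to K(R',S')$ induces a factor map $\rho(W)\colon(R,S)\to(R',S')$. Both operations respect compositions and identities, and $\rho(\widetilde g)=g$.
\item The homomorphisms $g\mapsto\widetilde g$ and $\rho$ between $C(R)\cap C(S)$ and $C(K(R,S))$ are continuous.
\item There is a flow $(V_t)_{t\in\R}$, commuting with $\widetilde g$ for all $g\in C(R)\cap C(S)$, such that $K(R,S)=V_1\widetilde S$ and $\rho(V_t)=\Id$. In particular, $\rho(K(R,S))=S$.
\end{enumerate}
\end{tw}

Taking $R=\Id$, we see that any example concerning isomorphism, factors, roots or embeddability in zero entropy has a counterpart among K-automorphisms.

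\begin{wn}\label{cor2}
Let $S,S'$ be $v$-slow. Then $K(\Id,S)$ is embeddable (has a root of order $k$) if and only if $S$ is embeddable (has a root of order $k$). Moreover, $K(\Id,S')$ is isomorphic to (is a factor of) $K(\Id,S)$ if and only if $S'$ is isomorphic to (is a factor of) $S$.
\end{wn}

Taking $S=\Id$ instead, we can allow arbitrary $R$.

\begin{wn}\label{cor3}
The isomorphism relation on $\Aut$ is continuously reducible to the isomorphism relation on $\cK$. In particular, K-automorphisms of a given entropy are not classifiable by countable structures.
\end{wn}

Newberger asked whether isomorphism of K-automorphisms is Borel and whether it can be reduced to an action of $S_\infty$ (see~\cite[Section~1.3]{Bu+}). The first part was settled in~\cite{GK}. Corollary~\ref{cor3} answers the second part in the negative. Unlike~\cite{GK}, we do not provide smooth models.

\subsubsection{Simplicity and (non-)uniqueness of the embedding}

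One could hope for a criterion in a class with few self-joinings, or for automorphisms already known to have all roots. We show that neither restriction helps. Recall that a tree on $\N$ is \emph{ill-founded} if it has an infinite branch, and that the ill-founded trees form a complete analytic set.

\begin{tw}\label{main3}
Let $\mathcal C$ be one of the following classes:
\begin{enumerate}[(a)]
\item ergodic automorphisms with discrete spectrum,
\item mixing 2-fold simple automorphisms,
\item $\cK$.
\end{enumerate}
There is a Borel map $\tau\mapsto T^\tau\in\mathcal C$, defined on the space of trees, such that $T^\tau$ always has roots of all orders and is embeddable if and only if $\tau$ is ill-founded.
\end{tw}

Thus even the algebraic condition for embeddability in the discrete spectrum case is not a Borel condition. Our last result complements the uniqueness theorems of~\cite{KP}.

\begin{tw}\label{main4}
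The set of $T\in\Aut$ which are the time-one map of exactly one flow is complete coanalytic. No Borel set decides uniqueness of the embedding even among time-one maps of mixing 2-fold simple flows.
\end{tw}

\subsubsection{Methods and related work}

The automorphism $K(R,S)$ is a skew product over the time-one map of a flow built from a hierarchy of blocks (Section~\ref{se:constr}). The design of this flow combines increasing deterministic spacers with small random ones. This idea, and the idea behind Lemma~\ref{sidon}, are due to Ornstein~\cite{Or73a} and Ornstein and Shields~\cite{OS}; for continuous time see Smorodinsky~\cite{Sm}. The closest predecessor of Theorem~\ref{main2} is Hoffman's K counterexample machine~\cite{Ho}, which reduces isomorphism of certain K-automorphisms to conjugacy of permutations.

Our input is an arbitrary admissible pair on a space $Y$. The fiber is $Y^\N$, and the cocycle keeps permuting its coordinates. Over a long time each single coordinate has little influence on what we observe. By concentration of measure, a factor map then has to respect the block structure (Section~\ref{se:align}). An entropy argument identifies its action on the fibers (Section~\ref{se:fibers}). Theorem~\ref{main1} and the corollaries are deduced in Section~\ref{se:roots}.

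Theorems~\ref{main3} and~\ref{main4} are proved in Section~\ref{se:simple}. There we code trees by divisibility conditions in torsion-free abelian groups, in the spirit of~\cite{DM,Ri}. We also borrow from~\cite[Section~4.2]{KP} the device of composing a compact group extension with a rotation of its fibers.

\section{Preliminaries}

All probability spaces are standard and may have atoms. Maps which agree almost everywhere are identified. We put $\N=\{1,2,\dots\}$ and $\T=\R/\Z$.

\subsection{Flows, entropy and joinings}

Groups of automorphisms carry the weak topology, and centralizers are closed subgroups. As usual, we identify measurable flows with continuous homomorphisms from $\R$ to the group of automorphisms. Both a root of $T$ and a flow with time-one map $T$ lie in $C(T)$.

We refer to~\cite{Gl} for entropy and joinings. For a finite partition $\alpha$ and an invariant $\sigma$-algebra $\cF$ we write $h(T,\alpha\,|\,\cF)=\lim_N\frac1NH(\bigvee_{t=0}^{N-1}T^{-t}\alpha\,|\,\cF)$. By the Rokhlin--Sinai theorem, $T$ is a K-automorphism if and only if $h(T,\alpha)>0$ for every non-trivial finite partition $\alpha$. An ergodic automorphism is \emph{2-fold simple} if each of its ergodic 2-fold self-joinings is either the product measure or the graph joining of an element of the centralizer. The definition for flows is the same.

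\subsection{Tools from probability}

Let $\Sigma_i$ be the group of permutations of $\N$ which fix all numbers greater than $i$, and let $\Sigma=\bigcup_i\Sigma_i$. By the Hewitt--Savage law, $\Sigma$ acts ergodically on every product space $(Y^\N,\nu^{\otimes\N})$.

We will also use the following form of the Efron--Stein inequality (see~\cite[Chapter~3]{BLM}). If $F$ is a function of finitely many independent variables, and changing the $i$-th variable changes $F$ by at most $d_i$, then
\begin{equation}\label{ES}
\Var(F)\leq\sum_id_i^2.
\end{equation}

\subsection{Tools from descriptive set theory}

A set $B$ in a Polish space is \emph{complete analytic} if it is analytic and every analytic subset of $\N^\N$ is the preimage of $B$ under a continuous map. By~\cite{Ke97}, Borel maps lead to the same notion. Complements of such sets are \emph{complete coanalytic}. A \emph{tree} is a non-empty set of finite sequences in $\N$ closed under taking initial segments. Trees form a compact metrizable space. We use the following facts from~\cite{Ke}:
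\begin{itemize}
\item a Borel homomorphism between Polish groups is continuous, and a continuous bijective one is a homeomorphism;
\item a non-meager analytic subgroup of a Polish group is open (Pettis);
\item for a Borel map between Polish spaces, the set of points with exactly one preimage is coanalytic (Luzin).
\end{itemize}
The flows on $[0,1]$ form a Polish space under uniform convergence on compact sets, and passing to the time-one map is continuous. So the embeddable automorphisms form an analytic set, and the uniquely embeddable ones form a coanalytic set. The set of $k$-th powers is analytic as well. The set $\cK$ is Borel, see~\cite{Fo}.

\begin{tw}[\cite{FRW}]\label{FRW}
The set of pairs of isomorphic automorphisms is a complete analytic subset of the Polish space of pairs of ergodic elements of $\Aut$.
\end{tw}

\section{Construction}\label{se:constr}

\subsection{The base flow}

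For $n\geq0$ put
$$
q_n=(n+10)!,\qquad s_n=2^{n+3},\qquad \Xi_n=2^{-n}\Z\cap[0,2^n).
$$
Given $L_0\in3\N$, define recursively
$$
c_n(j)=jL_n+s_nj^2,\qquad L_{n+1}=c_n(q_n).
$$
All $L_n$ are multiples of $3$ and $L_n\geq q_0\cdots q_{n-1}L_0$. We fix $L_0$ so large that
\begin{equation}\label{L0}
\sum_{n\geq0}\frac{s_nq_n^2}{L_n}<\frac1{100}\qquad\text{and}\qquad\sum_{n\geq0}\frac{\log\#\Xi_n}{L_n}<h_0.
\end{equation}
The first inequality gives
\begin{equation}\label{mass}
\frac{q_0\cdots q_{n-1}L_0}{L_n}=\prod_{m<n}\Big(1+\frac{s_mq_m}{L_m}\Big)^{-1}>\frac{99}{100}.
\end{equation}

Let $\Omega_0$ be a countable probability space, to be chosen in Lemma~\ref{entropy}. We give $\Xi_n$ and $\{0,\dots,q_n-1\}$ the uniform measures, and define product probability spaces
$$
\Omega_{n+1}=(\Xi_n\times\Omega_n)^{q_n},\qquad O_n=\{0,\dots,q_n-1\}\times\Xi_n\times(\Xi_n\times\Omega_n)^{q_n-1}.
$$
Elements of $\Omega_n$ are called \emph{fillings} of $[0,L_n)$. The entries of a filling of $[0,L_{n+1})$ are indexed by $0\leq j<q_n$. If the $j$-th entry is $(\xi,\omega)$, we think of a copy of $[0,L_n)$ with filling $\omega$ placed at $c_n(j)+\xi$. This copy lies in $[c_n(j),c_n(j+1))$, so different copies are disjoint.

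Let
$$
X_n=[0,L_n)\times\Omega_n\times O_n\times O_{n+1}\times\cdots,
$$
with coordinates $p_n,\omega_n,o_n,o_{n+1},\dots$. Denote the first two components of $o_n$ by $j_n$ and $\xi_n$. We embed $X_n$ into $X_{n+1}$ as follows. Put
\begin{equation}\label{pn}
p_{n+1}=p_n+c_n(j_n)+\xi_n,
\end{equation}
let $\omega_{n+1}$ have $(\xi_n,\omega_n)$ as its $j_n$-th entry and the last component of $o_n$ as its remaining entries, and keep $o_{n+1},o_{n+2},\dots$. Equip $[0,L_n)$ with Lebesgue measure divided by $q_0\cdots q_{n-1}$, and $X_n$ with the product measure. The embeddings preserve measure, and by~\eqref{mass} the resulting measure on $X=\bigcup_nX_n$ is finite. Let $\mu$ be its normalization.

We discard the null set on which $p_n$ or $L_n-p_n$ fails to tend to infinity. The flow $(T_t)_{t\in\R}$ on $(X,\mu)$ adds $t$ to $p_n$ and keeps the other coordinates of $X_n$, where $n$ is any index with $x\in X_n$ and $p_n+t\in[0,L_n)$. It is measurable and preserves $\mu$.

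The \emph{$n$-blocks of $x$} are the time intervals $t-p_n(T_tx)+[0,L_n)$, where $t$ is such that $T_tx\in X_n$. They are pairwise disjoint, each contains exactly $L_n$ integers, and each has a filling $\omega_n(T_tx)$. Let $\cS_n$ be the $\sigma$-algebra generated by the locations of all $m$-blocks with $m\geq n$. It is invariant under the flow, and $j_m,\xi_m$ are $\cS_n$-measurable for $m\geq n$. We record two properties.
\begin{itemize}
\item[(S1)] On $X_n$, every $\cS_n$-measurable function depends only on $p_n,o_n,o_{n+1},\dots$.
\item[(S2)] Conditionally on $\cS_n$, the fillings of the $n$-blocks are independent and have the law of $\Omega_n$. Together with $\cS_n$ they determine $x$.
\end{itemize}
To see (S2), note that for $m>n$ the coordinate $\omega_m$ consists of shifts from $\Xi_n,\dots,\Xi_{m-1}$ and of $q_n\cdots q_{m-1}$ elements of $\Omega_n$, all independent. On $X_m$, the $\sigma$-algebra $\cS_n$ depends only on these shifts and on $p_m,o_m,o_{m+1},\dots$.

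\begin{lm}\label{entropy}
The space $\Omega_0$ can be chosen so that $h(T_1)=h_0$.
\end{lm}
\begin{proof}
Suppose first that $\Omega_0$ is a point. Let $\alpha_k$ be the finite partition formed by $X\setminus X_k$ and the level sets of $(\omega_k,\lfloor2^kp_k\rfloor)$ in $X_k$. These partitions increase to the partition into points. Merging all atoms outside $\{p_k<1\}$ gives a partition $\alpha_k'$ which generates the same factor of $T_1$. Since $\mu(p_k<1)\leq1/L_k$, we get
$$
h(T_1,\alpha_k)\leq H(\alpha'_k)\leq\frac{\log\#\Omega_k}{L_k}+o(1)\leq\sum_{n<k}\frac{\log\#\Xi_n}{L_n}+o(1).
$$
Hence $h(T_1)<h_0$ by~\eqref{L0}.

For general $\Omega_0$, the system just considered is the factor $\cS_0$. By (S2), the extension attaches an independent symbol from $\Omega_0$ to each visit to $\{p_0<1\}$. This adds $\mu(p_0<1)H(\Omega_0)$ to the entropy, and $H(\Omega_0)$ can be any number in $[0,\infty]$.
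\end{proof}

\subsection{Comparing two orbits}

For $x,x'\in X_m$ let $D_m(x,x')=p_m(x')-p_m(x)$. For $a\in\R$ put
\begin{align*}
\sA_m(a)&=\{(x,x')\in X_m\times X_m\colon|D_m(x,x')-a|\leq2^m\},\\
\sB_m(a)&=\{(x,x')\in\sA_m(a)\colon j_m(x)\neq j_m(x')\}.
\end{align*}

\begin{lm}\label{sidon}
We have $\sA_m(a)\setminus\sB_m(a)\subset\sA_{m+1}(a)$. Moreover, for all $x,x'\in X$ and every interval $I\subset\Z$ with $\#I\geq L_{m+1}/3$,
$$
\#\{t\in I\colon(T_tx,T_tx')\in\sB_m(a)\}\leq\frac{14}{q_m}\#I.
$$
\end{lm}
\begin{proof}
For two points of $X_m$, write $j,j'$ and $\xi,\xi'$ for the values of $j_m$ and $\xi_m$. By~\eqref{pn},
\begin{equation}\label{Dm}
D_{m+1}=D_m+c_m(j')-c_m(j)+\xi'-\xi,\qquad|\xi'-\xi|<2^m.
\end{equation}
This gives the first assertion.

Next, consider the numbers
$$
c_m(j')-c_m(j)=(j'-j)L_m+s_m(j'-j)(j'+j),\qquad 0\leq j,j'<q_m,\ j\neq j'.
$$
Two pairs with different values of $j'-j$ give numbers at distance at least $L_m-2s_mq_m^2>s_m$. Two different pairs with the same value of $j'-j$ give numbers differing by a non-zero multiple of $s_m$. So different pairs always give numbers at distance at least $2^{m+3}$.

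Fix an $(m+1)$-block of $x$ and an $(m+1)$-block of $x'$. For $t$ in their intersection, $D_{m+1}(T_tx,T_tx')$ is a constant $D$. If moreover $(T_tx,T_tx')\in\sB_m(a)$, then by~\eqref{Dm} the corresponding indices satisfy $|c_m(j')-c_m(j)-(D-a)|\leq2^{m+1}$. At most one pair $j\neq j'$ does so. Hence all such $t$ lie in a single $m$-block of $x$, and at most $L_m$ of them are integers.

Each of the two points has at most $\#I/L_{m+1}+2\leq7\#I/L_{m+1}$ blocks of order $m+1$ which meet $I$. For two families of disjoint intervals, the number of intersecting pairs is at most the total number of intervals. So we have at most $14\#I/L_{m+1}$ pairs of blocks to consider, and $L_m/L_{m+1}\leq1/q_m$.
\end{proof}

Define $\beta(x)=\lfloor p_0(x)\rfloor$ for $x\in X_0$ and $\beta(x)=\ast$ otherwise. This finite-valued function detects the position of blocks of every order.

\begin{wn}\label{visible}
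Let $I$ be an interval of $L_n/3$ integers contained in an $n$-block of $x$ and in an $n$-block of $x'$. If $|D_n(T_tx,T_tx')|>2^n$ for $t\in I$, then $\beta(T_tx)\neq\beta(T_tx')$ for at least half of $t\in I$.
\end{wn}
\begin{proof}
By~\eqref{mass}, the proportion of $t\in I$ with $T_tx\notin X_0$ is at most $3/100$. If $T_tx\in X_0$ and $\beta(T_tx)=\beta(T_tx')$, then $(T_tx,T_tx')\in\sA_0(0)\setminus\sA_n(0)$. By Lemma~\ref{sidon} this pair is in $\sB_m(0)$ for some $m<n$, and the proportion of such $t$ is at most $\sum_m14/q_m<1/100$.
\end{proof}

\begin{wn}\label{dichotomy}
Let $\lambda$ be an ergodic self-joining of $T_1$ with $\limsup_n\sup_a\lambda(\sA_n(a))>0$. Then, for $\lambda$-a.e.\ $(x,x')$, we have $j_m(x)=j_m(x')$ for all large $m$.
\end{wn}
\begin{proof}
Integrating the estimate of Lemma~\ref{sidon} gives $\lambda(\sB_m(a))\leq14/q_m$. Hence the set $\sA_n(a)\setminus\bigcup_{m\geq n}\sB_m(a)$ has positive measure for some $n$ and $a$. By induction on $m$, each of its elements lies in $\sA_m(a)$ and satisfies $j_m(x)=j_m(x')$ for all $m\geq n$. The property in the assertion is $T_1\times T_1$-invariant, so it holds almost everywhere.
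\end{proof}

\subsection{The skew product}

Let $\Gamma=\Sigma\times\Z$. Using the rate $v$, choose $1\leq n_1<n_2<\cdots$ such that
\begin{equation}\label{ni}
i^3\,v(L_{n_i-1})\leq L_{n_i-1}.
\end{equation}
Put $e(n)=\#\{i\colon n_i<n\}$. We define labels $\gamma_n\colon\{0,\dots,q_n-1\}\to\Gamma$. For $n=n_i$ we let $\gamma_n$ map onto $\Sigma_i\times\{0,1\}$, taking each value equally often. This is possible since $2\cdot i!$ divides $q_n$. For all other $n$, $\gamma_n$ is constantly the unit element.

Write $\gamma_n(x)=\gamma_n(j_n(x))$ for $x\in X_n$, and let $\gamma_n(x)$ be the unit for $x\notin X_n$. For $n\leq m$ put
$$
\psi_{n,m}(x)=\gamma_n(x)\gamma_{n+1}(x)\cdots\gamma_{m-1}(x),\qquad\psi_m=\psi_{0,m}.
$$
The function $\psi_{n,m}$ is $\cS_n$-measurable and takes values in $\Sigma_{e(m)}\times\{0,\dots,e(m)\}$. On $X_m$, the function $\psi_m$ depends only on $(p_m,\omega_m)$. We will also use the following observation.
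\begin{itemize}
\item[(U)] Let $e(m)>e(n)$. If $(j_n,\dots,j_{m-1})$ is uniformly distributed, then the law of $\gamma_n(j_n)\cdots\gamma_{m-1}(j_{m-1})$ is the product of the uniform measure on $\Sigma_{e(m)}$ and the binomial law with parameters $e(m)-e(n)$ and $1/2$.
\end{itemize}
Since $j_m(T_tx)=j_m(x)$ for large $m$, the limit
$$
\varphi_t(x)=\lim_{m\to\infty}\psi_m(T_tx)\psi_m(x)^{-1}
$$
exists, and it defines a cocycle with values in $\Gamma$. It is attained as soon as $0$ and $t$ lie in one $m$-block of $x$. In particular $t\mapsto\varphi_t$ is continuous in measure.

Let $R,S$ be commuting automorphisms of $(Y,\nu)$, realized as commuting Borel bijections. Put $Z=Y^\N$ and $\omu=\mu\otimes\nu^{\otimes\N}$. The group $\Gamma$ acts on $Z$ by
$$
((\sigma,k)z)_i=R^kz_{\sigma^{-1}(i)}.
$$
For a map $g$ defined on $Y$, let $\widehat g$ be the map which applies $g$ to every coordinate of $z$, and let $\widetilde g(x,z)=(x,\widehat gz)$. On $(X\times Z,\omu)$ we define
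$$
V_t(x,z)=(T_tx,\varphi_t(x)z),\qquad K=K(R,S)=V_1\widetilde S.
$$
On each of the countably many sets $\{\varphi_1=\gamma\}\times Z$ we have $K=T_1\times\gamma\widehat S$. Hence $K(R,S)$ depends continuously on $(R,S)$. If $g$ is a factor map between pairs, then $\widetilde g$ intertwines the corresponding flows $(V_t)$ and the corresponding automorphisms $K$.

For a map $w$ from $X\times Z$ to a set on which $\Gamma$ acts, we write
$$
w^{(n)}(x,z)=\psi_n(x)^{-1}w(x,z).
$$
In particular, $z^{(n)}=\psi_n(x)^{-1}z$ is independent of $x$ and has law $\nu^{\otimes\N}$. On $X_n\times Z$ we will use the independent coordinates $p_n,\omega_n,o_n,o_{n+1},\dots,z^{(n)}$. As long as $p_n+t\in[0,L_n)$, the map $V_t$ changes only $p_n$, while $K^t$ also replaces $z^{(n)}$ by $\widehat S^tz^{(n)}$.

We need two sequences of $\sigma$-algebras on $X\times Z$. Let $\cD_n$ be generated by the set $X_n\times Z$ and by the restriction of $(p_n,\omega_n,z)$, or equivalently of $(p_n,\omega_n,z^{(n)})$, to this set. The $\cD_n$ increase to the whole $\sigma$-algebra. Let
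$$
\cF_n=\cS_n\vee\sigma(z^{(n)}).
$$
It is $K$-invariant, since $z^{(n)}\circ K^t=\psi_{n,m}(T_tx)\psi_{n,m}(x)^{-1}\widehat S^tz^{(n)}$ for large $m$.

\subsection{Auxiliary lemmas}

\begin{lm}\label{cpe}
If $\alpha$ is a finite partition with $h(K,\alpha\,|\,\cF_n)=0$, then $\alpha$ is $\cF_n$-measurable.
\end{lm}
\begin{proof}
Let $\eta$ be a finite partition determined by $\cF_n$ and by the fillings of the $n$-blocks which meet $[-r,r]$. Fix an integer $M>2r+L_n$ and put $\eta_i=K^{-iM}\eta$, $\alpha_i=K^{-iM}\alpha$. No $n$-block meets two of the intervals $[iM-r,iM+r]$. By (S2) and the independence of $z^{(n)}$ and $x$, the partitions $\eta_i$ are conditionally independent given $\cF_n$. Therefore
$$
NH(\eta\,|\,\cF_n)=H\Big(\bigvee_{i=0}^{N-1}\eta_i\,\Big|\,\cF_n\Big)\leq H\Big(\bigvee_{i=0}^{N-1}\alpha_i\,\Big|\,\cF_n\Big)+NH(\eta\,|\,\alpha\vee\cF_n).
$$
The first term on the right is $o(N)$, so $H(\eta\,|\,\cF_n)\leq H(\eta\,|\,\alpha\vee\cF_n)$. By (S2), such $\eta$ approximate any finite partition as $r\to\infty$. Letting $\eta\to\alpha$ gives $H(\alpha\,|\,\cF_n)=0$.
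\end{proof}

\begin{lm}\label{constant}
Let $\Gamma$ act by Borel maps on a standard Borel space $Z'$. Let $w\colon X\times Z\to Z'$ be such that $w^{(n)}$ is $\cF_n$-measurable for every $n$. Then $w(x,z)=G(z)$ a.e.\ for some $\Gamma$-equivariant map $G\colon Z\to Z'$.
\end{lm}
\begin{proof}
We first show that
\begin{equation}\label{equiv}
w\circ V_t=\varphi_t(x)w\quad\text{a.e., for each }t\in\R.
\end{equation}
Let $t$ be a dyadic rational. On the part of $X_n\times Z$ where $p_n+t\in[0,L_n)$ and $\xi_n-t\in\Xi_n$, let $\Theta_n$ replace $(p_n,\xi_n)$ by $(p_n+t,\xi_n-t)$ and keep all other coordinates, including $z^{(n)}$. This is a measure-preserving injection, and the measure of its domain tends to $1$.

The map $\Theta_n$ does not change $p_{n+1},o_{n+1},o_{n+2},\dots$ or $z^{(n+1)}$. By (S1) it does not change $w^{(n+1)}$. It also keeps $j_n$, hence $w^{(n)}$. Moreover, $\Theta_n$ and $V_t$ produce the same values of $(p_n,\omega_n,z^{(n)})$. This has two consequences. First, $w\circ\Theta_n=\psi_n(T_tx)w^{(n)}=\varphi_t(x)w$ on the domain of $\Theta_n$. Second, $F\circ\Theta_n=F\circ V_t$ there for $\cD_n$-measurable $F$, so by approximation $F\circ\Theta_n\to F\circ V_t$ in measure for every measurable real function $F$. Taking for $F$ the composition of $w$ with a Borel injection $Z'\to[0,1]$, we get~\eqref{equiv} for dyadic $t$. The general case follows by continuity in measure.

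On $X_n\times Z$ the function $w^{(n)}$ does not depend on $\omega_n$, by (S1). By~\eqref{equiv} and Fubini's theorem, it does not depend on $p_n$ either. Let $\mathcal L$ be the standard Borel space of a.e.\ classes of measurable maps $Z\to Z'$, with the action $(\gamma\cdot G)(z)=\gamma G(\gamma^{-1}z)$, and put $G_x=w(x,\cdot)\in\mathcal L$. We have shown that there are measurable maps $\Phi_n$ with values in $\mathcal L$ such that
\begin{equation}\label{Gx}
G_x=\psi_n(x)\cdot\Phi_n(o_n,o_{n+1},\dots)\quad\text{for a.e. }x\in X_n.
\end{equation}

Fix $l$ and let $n>l$. On $X_l$ we have $\psi_n=\psi_l\psi_{l,n}$, and the three variables $(p_l,\omega_l)$, $\psi_{l,n}$ and $(o_n,o_{n+1},\dots)$ are independent. Let $\kappa_n$ be the law of $\psi_{l,n}$ on $X_l$. By (U), $\|\gamma\kappa_n-\kappa_n\|_1\to0$ for each $\gamma\in\Gamma$. For a Borel set $B\subset\mathcal L$, formula~\eqref{Gx} gives, on $X_l$,
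$$
\mu(G_x\in B\,|\,p_l,\omega_l)=\sum_{\gamma\in\Gamma}(\psi_l\kappa_n)(\gamma)\,\PP(\gamma\cdot\Phi_n\in B),
$$
where $\PP$ is the law of $(o_n,o_{n+1},\dots)$. Letting $n\to\infty$, we see that the left-hand side is constant on $X_l$. As $l\to\infty$, it converges to the indicator of $\{G_x\in B\}$ by the martingale theorem. So this set has measure $0$ or $1$ for every $B$, and $G_x$ is a.e.\ equal to one map $G$.

Finally, \eqref{Gx} shows that $\psi_n(x)^{-1}\cdot G$ does not depend on $(p_n,\omega_n)$. On $X_n$, the function $\psi_n$ takes every value in $\Sigma_{e(n)}\times\{0,\dots,e(n)\}$ with positive probability. Hence all these elements fix $G$, and as $n$ varies they generate $\Gamma$.
\end{proof}

The next lemma is the only place where slowness is used.

\begin{lm}\label{zero}
Let $(R',S')$ be an admissible pair on $(Y',\nu')$ and let $Z'=(Y')^\N$. Let $w\colon X\times Z\to Z'$ satisfy $w\circ K=\varphi_1(x)\widehat{S'}w$. Suppose that there are maps $y_m\colon X\times Z\to Z'$ with law $(\nu')^{\otimes\N}$ such that $\omu(w^{(m)}\neq y_m)\to0$. Then $h(K,\alpha\,|\,\cS_n)=0$ for every $n$ and every finite partition $\alpha$ measurable with respect to $w^{(n)}$.
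\end{lm}
\begin{proof}
If $B\subset Z'$ is null then so is $\Gamma B$, and $\omu(w^{(n)}\in B)\leq\omu(w^{(m)}\in\Gamma B)\to0$. Thus the law of $w^{(n)}$ is absolutely continuous. The partitions satisfying~\eqref{slow} for $S'$ are closed under finite joins and generate. So we may assume that $\alpha$ records the atoms of one such partition $Q$ which contain the first $l$ coordinates of $w^{(n)}$.

Take $i\geq l$ with $m:=n_{i+1}>n$, so that $e(m)=i$, and put $N=L_{m-1}$. Consider the set where $x\in X_m$, $p_m<L_m-N$ and $w^{(m)}=y_m$. The measure $\delta_i$ of its complement tends to $0$ as $i\to\infty$. On this set
$$
w^{(n)}\circ K^t=\psi_{n,m}(T_tx)\,\widehat{S'}^{\,t}y_m\qquad(0\leq t<N).
$$
The factors $\psi_{n,m}(T_tx)$ are $\cS_n$-measurable and belong to $\Sigma_i\times\{0,\dots,i\}$. Hence on this set the $\alpha$-name of length $N$ is determined by $\cS_n$ and by the $(S',Q)$-names of length $N$ of the points $(R')^k(y_m)_j$, where $0\leq k\leq i$ and $1\leq j\leq i$. Each of these points has law $\nu'$. Therefore, for a constant $C$ depending only on $Q$,
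$$
\frac1NH\Big(\bigvee_{t=0}^{N-1}K^{-t}\alpha\,\Big|\,\cS_n\Big)\leq\frac{\log2}N+C\,i(i+1)\frac{v(N)}N+\delta_i\log\#\alpha.
$$
By~\eqref{ni}, the right-hand side tends to $0$ as $i\to\infty$.
\end{proof}

\subsection{The K-property}

\begin{pr}\label{isK}
For every admissible pair, $K(R,S)$ is a K-automorphism of entropy $h_0$.
\end{pr}
\begin{proof}
Suppose that $h(K,\alpha)=0$. By Lemma~\ref{cpe}, $\alpha$ is $\cF_n$-measurable for all $n$. View $\alpha$ as a map into a finite set with the trivial action of $\Gamma$. By Lemma~\ref{constant} it is a $\Sigma$-invariant function of $z$, so it is constant by the Hewitt--Savage law.

Lemma~\ref{zero} with $w=z$, $y_m=z^{(m)}$ and $n=0$ shows that $K$ has zero entropy relative to its factor $T_1$. Hence $h(K)=h(T_1)=h_0$.
\end{proof}

\section{Factor maps}

In this section $K=K(R,S)$, where $(R,S)$ is admissible. We write $\zeta=(x,z)$ for points of $X\times Z$.

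\subsection{Action on the blocks}\label{se:align}

\begin{pr}\label{align}
Let $\pi\colon X\times Z\to X$ be any factor map from $K$ to $T_1$. Then, for a.e.\ $\zeta=(x,z)$, we have $j_m(\pi\zeta)=j_m(x)$ for all large $m$.
\end{pr}
\begin{proof}
Let $\lambda$ be the law of $(x,\pi\zeta)$. It is an ergodic self-joining of $T_1$, by Proposition~\ref{isK}. We will verify the hypothesis of Corollary~\ref{dichotomy}.

\emph{Step 1: approximation by a finite code.} Let $\vep=10^{-5}$. Since the $\cD_k$ increase to the whole $\sigma$-algebra, there are $k,l\in\N$ and a function $b$ with $\omu(b\neq\beta\circ\pi)<\vep$, which equals $\ast$ outside $X_k\times Z$ and which on $X_k\times Z$ is a finite-valued Borel function of
$$
p_k,\ \omega_k,\ z^{(k)}_1,\dots,z^{(k)}_l.
$$
By continuity of the flow, there is $r\in\N$ such that
\begin{equation}\label{approx}
\omu(b\circ V_s\neq\beta\circ\pi)<\vep\quad\text{for }|s|\leq1/r.
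\end{equation}
From now on $k,l,r$ are fixed and $n$ is large. In particular $e(n)>\max(e(k),l)$.

Let $E_n=\{\zeta\in X_n\times Z\colon p_n<1\}$. The sets $K^tE_n$, $0\leq t<L_n$, partition $X_n\times Z$. For $\zeta\in E_n$ and $\theta\in[0,1)$ define two words of length $L_n$:
$$
\name(\zeta)=\big(\beta(T_t\pi\zeta)\big)_{0\leq t<L_n},\qquad
\name_\theta(\zeta)=\big(b(V_{\theta-p_n(x)}K^t\zeta)\big)_{0\leq t<L_n}.
$$
The $t$-th letter of $\name_\theta(\zeta)$ is the value of $b$ at a point whose coordinates $(p_n,\omega_n,z^{(n)})$ are $(t+\theta,\omega_n(x),\widehat S^tz^{(n)})$. Hence $\name_\theta(\zeta)$ depends only on $\theta$, $\omega_n$ and $z^{(n)}$. Let $d$ be the normalized Hamming distance between words.

\emph{Step 2: choice of a good set.} Divide $[0,1)$ into $r$ equal intervals. Choose $\zeta\in E_n$ according to the normalized measure, and then choose $\theta$ uniformly in the interval which contains $p_n(x)$. Given $\zeta$, the variable $\theta-p_n(x)$ lies in $[-1/r,1/r]$ and has density at most $r$. By~\eqref{approx}, the mean of $d(\name(\zeta),\name_\theta(\zeta))$ is at most $2\vep/\mu(X_n)<3\vep$. Since $\pi$ preserves measure, the mean proportion of $t\in\{0,\dots,L_n-1\}$ with $T_t\pi\zeta\notin X_n$ is at most $\mu(X\setminus X_n)/\mu(X_n)$, which tends to $0$. Thus, for large $n$, with probability at least $9/10$ the distance is at most $1/100$ and the proportion is at most $1/3$.

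At most two $n$-blocks of $\pi\zeta$ meet $\{0,\dots,L_n-1\}$, each in an initial or a final segment. If together they cover two thirds of this set, then one of them contains its first or its last third. By Fubini's theorem we can therefore fix one of these two thirds, say $I$, one of the $r$ intervals, say $J$, and $\theta\in J$, with the following property. If $\PP$ is the normalized restriction of $\omu$ to $\{\zeta\in E_n\colon p_n\in J\}$ and $\cE$ is the set of $\zeta$ in this set for which
$$
d(\name(\zeta),\name_\theta(\zeta))\leq1/100\quad\text{and}\quad I\text{ lies in one $n$-block of }\pi\zeta,
$$
then $\PP(\cE)\geq2/5$.

For $\zeta\in\cE$, the number $\Delta(\zeta)=D_n(T_tx,T_t\pi\zeta)$ does not depend on $t\in I$. Let $\zeta_1,\zeta_2\in\cE$. For $t\in I$, the number $D_n(T_t\pi\zeta_1,T_t\pi\zeta_2)$ differs from $\Delta(\zeta_2)-\Delta(\zeta_1)$ by less than $1$. So Corollary~\ref{visible} gives
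\begin{equation}\label{far}
|\Delta(\zeta_1)-\Delta(\zeta_2)|\geq2^{n+1}\ \Longrightarrow\ d(\name_\theta(\zeta_1),\name_\theta(\zeta_2))\geq\frac16-\frac2{100}>\frac17.
\end{equation}

\emph{Step 3: concentration.} Under $\PP$, the $q_{n-1}$ entries of $\omega_n$ and the coordinates of $z^{(n)}$ are independent. We estimate the influence of each of them on $\name_\theta$.

Changing the $j$-th entry of $\omega_n$ affects only the letters with $t+\theta\in[c_{n-1}(j),c_{n-1}(j+1))$. There are at most $2L_{n-1}$ of these, so the word moves by at most $2/q_{n-1}$.

Now fix $\omega_n$. It places in $[0,L_n)$ one $k$-block for each address $(j_k,\dots,j_{n-1})$, and each such block accounts for $L_k$ letters. All other letters are $\ast$. Within a given $k$-block, the $t$-th letter depends on $z^{(n)}$ only through the first $l$ coordinates of $\gamma\widehat S^tz^{(n)}$, where $\gamma=\gamma_k(j_k)\cdots\gamma_{n-1}(j_{n-1})$. So the coordinate $z^{(n)}_i$ matters there only if $\sigma(i)\leq l$, where $\sigma$ is the $\Sigma$-component of $\gamma$. By (U), this holds for a proportion $l/e(n)$ of the addresses if $i\leq e(n)$, and for none if $i>e(n)$.

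By~\eqref{ES}, every function $F$ of $\name_\theta$ which is $1$-Lipschitz for $d$ therefore satisfies
\begin{equation}\label{var}
\Var_\PP(F)\leq\frac4{q_{n-1}}+\frac{l^2}{e(n)}.
\end{equation}

\emph{Step 4: conclusion.} We claim that for large $n$ there is $a\in\R$ with
\begin{equation}\label{atom}
\PP(\zeta\in\cE,\ |\Delta(\zeta)-a|\leq2^n)>1/100.
\end{equation}
Suppose not. Tile $\R$ by consecutive half-open intervals of length $2^{n+1}$, and give each tile the $\PP$-measure of its preimage under $\Delta$. Each tile has mass at most $1/100$, and either the even or the odd tiles have total mass at least $1/5$. Split the tiles of that parity into two families, each of mass at least $1/12$, and let $\cE_1,\cE_2\subset\cE$ be their preimages. Let $F(\zeta)$ be the distance from $\name_\theta(\zeta)$ to the set $\name_\theta(\cE_1)$. Then $F=0$ on $\cE_1$ and, by~\eqref{far}, $F\geq1/7$ on $\cE_2$. Hence $\Var_\PP(F)\geq(12\cdot7)^{-2}$. This contradicts~\eqref{var} for large $n$, and the claim follows.

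The images of the set in~\eqref{atom} under $K^t$, $t\in I$, are pairwise disjoint, and on each of them $(x,\pi\zeta)\in\sA_n(a)$. Thus
$$
\lambda(\sA_n(a))\geq\frac{L_n}3\cdot\frac{\mu(X_n)}{rL_n}\cdot\frac1{100}\geq\frac1{400r}
$$
for all large $n$, with $a$ depending on $n$. Corollary~\ref{dichotomy} completes the proof.
\end{proof}

\subsection{Action on the fibers}\label{se:fibers}

Let $(R',S')$ be a second admissible pair, acting on $(Y',\nu')$. Put $Z'=(Y')^\N$ and $K'=K(R',S')$.

\begin{pr}\label{fibers}
Let $W\colon(x,z)\mapsto(x',z')$ be a factor map from $K$ to $K'$. There is a unique factor map $g\colon(R,S)\to(R',S')$ such that, almost everywhere,
\begin{equation}\label{rho}
\psi_m(x')^{-1}z'=\widehat g\big(\psi_m(x)^{-1}z\big)\quad\text{for all large }m.
\end{equation}
\end{pr}
\begin{proof}
Put $y_m=\psi_m(x')^{-1}z'$. As a function on $X\times Z$, it has law $(\nu')^{\otimes\N}$. By Proposition~\ref{align} applied to $\pi(x,z)=x'$, almost surely $\gamma_m(x)=\gamma_m(x')$ for large $m$. So the sequence $\psi_m(x)y_m$ is eventually constant. Denote its limit by $w$. Then, almost everywhere,
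\begin{equation}\label{wm}
w^{(m)}=y_m\quad\text{for all large }m.
\end{equation}
Since $WK=K'W$, we also have $y_m\circ K=\widehat{S'}y_m$ for large $m$. Hence
\begin{equation}\label{wK}
w\circ K=\varphi_1(x)\widehat{S'}w.
\end{equation}

Lemma~\ref{zero} now applies. As $\cS_n\subset\cF_n$, Lemma~\ref{cpe} shows that $w^{(n)}$ is $\cF_n$-measurable for every $n$. By Lemma~\ref{constant}, $w(x,z)=G(z)$ with $G$ being $\Gamma$-equivariant.

The first coordinate of $G(z)$ is invariant under the permutations in $\Sigma$ which fix $1$. By the Hewitt--Savage law it equals $g(z_1)$ for some measurable $g\colon Y\to Y'$. Equivariance under $\Sigma$ gives $G=\widehat g$, equivariance under $\Z$ gives $gR=R'g$, and~\eqref{wK} gives $gS=S'g$. Since $w^{(m)}=\widehat g(z^{(m)})$, formula~\eqref{wm} becomes~\eqref{rho}. Comparing the laws of the two sides as $m\to\infty$, we see that $g$ carries $\nu$ to $\nu'$. Finally, if $g_1$ also satisfies~\eqref{rho}, then $\nu(g\neq g_1)=\omu\big(g(z_1^{(m)})\neq g_1(z_1^{(m)})\big)\to0$.
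\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The K-property and the value of the entropy are given by Proposition~\ref{isK}. Define $\rho(W)=g$ by Proposition~\ref{fibers}. The characterization~\eqref{rho} shows that $\rho$ respects compositions and identities, so it sends isomorphisms to isomorphisms. It also gives $\rho(\widetilde g)=g$. Since $z^{(m)}\circ V_t=z^{(m)}$ for large $m$, it gives $\rho(V_t)=\Id$.

The map $g\mapsto\widetilde g$ is clearly continuous. For $W\in C(K)$ and measurable $A,B\subset Y$, formula~\eqref{rho} yields
$$
\nu\big(A\cap\rho(W)^{-1}B\big)=\lim_{m\to\infty}\omu\big(\{z^{(m)}_1\in A\}\cap W^{-1}\{z^{(m)}_1\in B\}\big).
$$
Each term on the right is continuous in $W$. So $\rho$ is a Borel homomorphism between Polish groups, and hence it is continuous.
\end{proof}

\section{Embeddability and roots of K-automorphisms}\label{se:roots}

\subsection{Transfer of flows and roots}

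\begin{pr}\label{transfer}
Let $(R,S)$ be admissible. Then $K(R,S)$ is embeddable if and only if $S$ is the time-one map of a flow commuting with $R$. It has a root of order $k$ if and only if $S$ has a root of order $k$ commuting with $R$.
\end{pr}
\begin{proof}
If $(S_t)$ is a flow commuting with $R$ and $S_1=S$, then $(V_t\widetilde{S_t})$ is a flow with time-one map $K(R,S)$. Conversely, a flow $(W_t)$ with $W_1=K(R,S)$ lies in $C(K(R,S))$. By Theorem~\ref{main2}, $(\rho(W_t))$ is then a flow commuting with $R$, and $\rho(W_1)=S$. In the same way a root $g\in C(R)$ of $S$ gives the root $V_{1/k}\widetilde g$, and a root $W$ of $K(R,S)$ gives the root $\rho(W)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor2} and~\ref{cor3}]
Corollary~\ref{cor2} follows from Proposition~\ref{transfer} and Theorem~\ref{main2}(i). The identity is $v$-slow, so $R\mapsto K(R,\Id)$ is defined on all of $\Aut$. It is continuous, and by Theorem~\ref{main2}(i) it preserves and reflects isomorphism. Here and below we identify the fixed non-atomic space $X\times Y^\N$ with $[0,1]$. The last assertion of Corollary~\ref{cor3} follows from Hjorth's theorem~\cite{Hj} that isomorphism on $\Aut$ is not classifiable by countable structures.
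\end{proof}

\subsection{Reduction of the isomorphism problem}

The odometer on the profinite completion $\widehat\Z$ of $\Z$ has no roots, but its product with the identity on a non-atomic space is embeddable. Such a flow has to move the ergodic components. We will choose $R$ which permits this motion exactly when $A_0$ and $A_1$ are isomorphic.

\begin{proof}[Proof of Theorem~\ref{main1}]
Fix any rate $v$. Let $U=\{0,1\}^\N$ with the fair coin measure. Give $\N\times[0,1]$ the product of the weights $2^{-i}$ and Lebesgue measure, and for $u\in U$ put
$$
B_u(i,y)=(i,A_{u_i}y),\qquad R_u=K(B_u,\Id).
$$
The automorphisms $R_u$ are ergodic, they act on one space $Y_1$, and they depend continuously on $(u,A_0,A_1)$. On $Y=U\times Y_1\times\widehat\Z$, with the product measure, define
$$
R(u,y,c)=(u,R_uy,c),\qquad S(u,y,c)=(u,y,c+1).
$$
These maps commute. The finite $S$-invariant partitions generate, so the pair is admissible. We put
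$$
T=K(R,S).
$$
By dominated convergence $R$, and hence $T$, depends continuously on $(A_0,A_1)$.

Suppose that $A_1=fA_0f^{-1}$. Let $f_u(i,y)=(i,f^{u_i}y)$ and let $\mathbf0\in U$ be the zero sequence. Then $R_u=\widetilde{f_u}R_{\mathbf0}\widetilde{f_u}^{-1}$. The automorphism $(u,y,c)\mapsto(u,\widetilde{f_u}y,c)$ commutes with $S$ and conjugates $\Id\times R_{\mathbf0}\times\Id$ to $R$. So we may assume that $R$ has this product form. Identify $U$ with $[0,1)$. The flow
$$
S_t(u,y,c)=(u+t-\lfloor u+t\rfloor,\ y,\ c+\lfloor u+t\rfloor)
$$
commutes with $R$, and $S_1=S$. By Proposition~\ref{transfer}, $T$ is embeddable.

Suppose now that $A_0$ and $A_1$ are not isomorphic. The ergodic components of $B_u$ have pairwise different masses, and the one of mass $2^{-i}$ is $A_{u_i}$. So the $B_u$ are pairwise non-isomorphic, and by Theorem~\ref{main2} so are the $R_u$.

Let $g\in C(R)\cap C(S)$. It preserves the $\sigma$-algebra $\sigma(u,y)$ of $S$-invariant sets, the $\sigma$-algebra $\sigma(u,c)$ of $R$-invariant sets, and their intersection $\sigma(u)$. On $\sigma(u,y)$ it has the form $(u,y)\mapsto(\overline gu,g_uy)$, where for a.e.\ $u$ the map $g_u$ is an isomorphism between $R_u$ and $R_{\overline gu}$. Hence $\overline g=\Id$. On $\sigma(u,c)$ the map $g$ therefore fixes $u$ and commutes with the ergodic rotation $c\mapsto c+1$. So it has the form $(u,c)\mapsto(u,c+a(u))$. If $g^k=S$, then $ka(u)=1$ in $\widehat\Z$, which is impossible modulo $k$ for $k\geq2$. By Proposition~\ref{transfer}, $T$ has no roots.
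\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The sets in question are analytic. By Theorem~\ref{main1}, the complete analytic set of Theorem~\ref{FRW} is a continuous preimage of each of them. It is also a continuous preimage of any set which contains the embeddable elements of $\cK$ and omits those without roots. Such a set cannot be Borel.
\end{proof}

\section{Discrete spectrum and simplicity}\label{se:simple}

\subsection{One-parameter subgroups of compact groups}

For a finite sequence $s$ and $i\in\N$, let $si$ be the sequence $s$ followed by $i$. For a tree $\tau$, let $\tau^\ast$ be the set of its elements which lie on an infinite branch. Fix a map from $\N$ onto $\N$ with infinite fibers and apply it termwise to sequences. Replacing $\tau$ by its preimage is a continuous operation which preserves and reflects ill-foundedness. We will always make this replacement, so that
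\begin{equation}\label{branching}
\text{for every }s\in\tau^\ast\text{ there are infinitely many }i\text{ with }si\in\tau^\ast.
\end{equation}

Fix real numbers $\alpha_s$, indexed by all finite sequences, which together with $1$ are linearly independent over $\Q$. Fix also pairwise distinct odd primes $\ell_{s,n}$, $n\in\N$. Put $\alpha^\tau_s=\alpha_s$ for $s\in\tau$ and $\alpha^\tau_s=0$ otherwise. Let $M_\tau$ be the subgroup of $\R$ generated by all numbers
\begin{equation}\label{gen}
1,\qquad\frac{1+\alpha_\varnothing}2,\qquad\alpha^\tau_s,\qquad\frac1{\ell_{s,n}}\Big(\alpha^\tau_s-\sum_{i=1}^n\alpha^\tau_{si}\Big).
\end{equation}

\begin{lm}\label{algebra}
We have $M_\tau\cap\Q=\Z$. For each $\epsilon\in\{0,1\}$, there is a non-zero homomorphism $f\colon M_\tau\to\Z$ with $f(1)=\epsilon$ if and only if $\tau$ is ill-founded.
\end{lm}
\begin{proof}
Suppose that an integer combination of the numbers~\eqref{gen} is rational. Its coefficient at $\alpha_\varnothing$ vanishes. Since the primes are odd, $(1+\alpha_\varnothing)/2$ is used an even number of times, so the combination is an integer.

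Let $\tau$ be well-founded and let $f\colon M_\tau\to\Z$ be a homomorphism. If $f(\alpha^\tau_{si})=0$ for all $i$, then $f(\alpha^\tau_s)$ is divisible by all $\ell_{s,n}$, so it is zero. As $\tau$ has no infinite branch, it follows that $f(\alpha^\tau_s)=0$ for all $s$. Hence $f(1)=2f((1+\alpha_\varnothing)/2)$ is even, and $f=0$ if $f(1)=0$.

Let $\tau$ be ill-founded. It suffices to find integers $f_s$, vanishing outside $\tau^\ast$, such that $f_\varnothing\neq0$, $f_\varnothing\equiv\epsilon\pmod2$ and
\begin{equation}\label{congr}
f_s\equiv\sum_{i=1}^nf_{si}\pmod{\ell_{s,n}}\quad\text{for all }s\in\tau^\ast,\ n\in\N.
\end{equation}
Indeed, the $\Q$-linear map with $1\mapsto\epsilon$ and $\alpha_s\mapsto f_s$ then sends all numbers~\eqref{gen} to integers.

For $s\in\tau^\ast$ let $i_1<i_2<\cdots$ be the numbers given by~\eqref{branching}, and let $P_s=\prod_{n<i_1}\ell_{s,n}$. We choose each $f_s$ to be a multiple of $P_s$. This gives~\eqref{congr} for $n<i_1$. Start with $f_\varnothing=(2-\epsilon)P_\varnothing$. Given $f_s$, choose $f_{si_1},f_{si_2},\dots$ in turn, so that $f_{si_k}$ is a multiple of $P_{si_k}$ and~\eqref{congr} holds for $i_k\leq n<i_{k+1}$. At each step these are finitely many congruences for $f_{si_k}$ modulo distinct primes, so the Chinese remainder theorem applies.
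\end{proof}

By Lemma~\ref{algebra}, $\Lambda_\tau=M_\tau/\Z$ is a non-trivial, countable, torsion-free subgroup of $\T$. Its dual $G_\tau=\mathrm{Hom}(\Lambda_\tau,\T)$ is an infinite compact metrizable abelian group, which is connected and divisible. Let $g_\tau\in G_\tau$ be the inclusion $\Lambda_\tau\to\T$. It is injective, so it generates a dense subgroup of $G_\tau$.

\begin{lm}\label{onepar}
The following are equivalent:
\begin{enumerate}[(i)]
\item $\tau$ is ill-founded;
\item there is a continuous homomorphism $\vartheta\colon\R\to G_\tau$ with $\vartheta(1)=g_\tau$;
\item there is a non-trivial continuous homomorphism $\vartheta\colon\R\to G_\tau$ with $\vartheta(1)=0$.
\end{enumerate}
\end{lm}
\begin{proof}
By duality, the continuous homomorphisms are $\vartheta(t)(\lambda)=t\,r(\lambda)\bmod1$, where $r\in\mathrm{Hom}(\Lambda_\tau,\R)$. We view $r$ as a homomorphism $M_\tau\to\R$ with $r(1)=0$. Then $\vartheta(1)=g_\tau$ means that $f(\alpha)=\alpha-r(\alpha)$ takes integer values, and here $f(1)=1$. Similarly, $\vartheta(1)=0$ means that $f=r$ takes integer values, and here $f(1)=0$. Every $f$ as in Lemma~\ref{algebra} arises in one of these ways.
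\end{proof}

The systems built below depend on $\tau$ in a Borel way, for the following reason. The generators~\eqref{gen} form a sequence which is continuous in $\tau$. Evaluation on them identifies $G_\tau$ with a closed subgroup of $\T^\N$, in which $g_\tau$ is continuous in $\tau$. The Haar measure of $G_\tau$ is the weak limit of $\frac1N\sum_{n<N}\delta_{ng_\tau}$, so it is Borel in $\tau$. Finally, a Borel family of non-atomic probability measures on a standard Borel space is carried to Lebesgue measure by a Borel family of isomorphisms: identify the space with $[0,1]$ and use distribution functions.

\begin{proof}[Proof of Theorem~\ref{main3} in cases (a) and (c)]
Let $S_\tau$ be the rotation of $G_\tau$ by $g_\tau$. It is ergodic, and its centralizer is the group $G_\tau$ of all rotations. By divisibility it has roots of all orders. By Lemma~\ref{onepar} it is embeddable if and only if $\tau$ is ill-founded. This proves case (a).

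If $Q$ is the preimage of the partition $\{[0,1/2),[1/2,1)\}$ under a character $G_\tau\to\T$, then $\bigvee_{t<N}S_\tau^{-t}Q$ has at most $2N$ atoms. Such partitions generate. So all $S_\tau$ are $v$-slow for $v(N)=1+\log N$, and by Corollary~\ref{cor2} the automorphisms $K(\Id,S_\tau)$ give case (c).
\end{proof}

\subsection{2-fold simple automorphisms}

Let $\cH=(H_t)_{t\in\R}$ be the horocycle flow associated with a maximal non-arithmetic cocompact lattice in $PSL_2(\R)$. It is mixing and, by Ratner's theorem~\cite{Ra}, it has minimal self-joinings. By~\cite{JR} (see also the proof of~\cite[Proposition~3.1]{KP}), $H_1$ has the same ergodic self-joinings as the flow: the product measure and the graph joinings of the maps $H_t$. The next lemma is standard, and we include a proof for completeness.

\begin{lm}\label{wmext}
For every compact connected metrizable abelian group $G$, the flow $\cH$ has a weakly mixing $G$-extension.
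\end{lm}
\begin{proof}
Represent $\cH$ as a special flow over an ergodic aperiodic automorphism $B$, with roof function $r$. A measurable $G$-valued function $\phi$ on the base defines a $G$-extension of $\cH$, namely the special flow over the skew product $B_\phi$ with the same roof. This flow is weakly mixing unless, for some non-trivial character $\chi\colon G\to\T$ and some $c\in\R$, the function $\chi\circ\phi-cr\bmod1$ is a coboundary.

Fix $\chi$. The functions $\phi$ for which such $c$ exists form an analytic subgroup of the Polish group of all $\phi$. This subgroup contains the coboundaries, which are dense by Rokhlin's lemma. By Pettis' theorem it is either meager or the whole group.

Take a $\{0,1/2\}$-valued function defining an ergodic two-point extension of $B$ (see~\cite{JP}). It is not a $\T$-valued coboundary. Since $\chi$ is onto, it has the form $\chi\circ\phi$. If $\chi\circ\phi-cr$ were a coboundary, then so would be $2cr$. Then $2c$ would be an eigenvalue of $\cH$, so $c=0$, a contradiction. Thus our subgroup is meager for each of the countably many $\chi$, and a generic $\phi$ works.
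\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3} in case (b) and of Theorem~\ref{main4}]
Let $D$ be the $\Q$-linear span of all $\alpha_s$, viewed as a discrete group. By Lemma~\ref{wmext}, fix a weakly mixing extension of $\cH$ by the dual group $\widehat D$. Since $M_\tau\cap\Q=\Z$, the projection $\Q\oplus D\to D$ induces an injection $\Lambda_\tau\to D$. Its dual is a continuous surjection $\widehat D\to G_\tau$, which depends on $\tau$ in a Borel way. Pushing the cocycle forward, we get a weakly mixing $G_\tau$-extension $(H^\tau_t)$ of $\cH$.

For $g\in G_\tau$ let $\sigma_g$ be the rotation of the fibers by $g$, and put
$$
U_g=H_1^\tau\circ\sigma_g.
$$
This is a $G_\tau$-extension of $H_1$. On the subspace of $L^2$ corresponding to a given character of $G_\tau$, it acts as a scalar multiple of $H^\tau_1$. Hence it is weakly mixing. A weakly mixing compact group extension of a mixing automorphism is mixing~\cite{Ru}, so $U_g$ is mixing.

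Let $\lambda$ be an ergodic self-joining of $U_g$. Suppose first that it projects onto the product joining of $H_1$. The compact group extension $U_g\times U_g$ of $H_1\times H_1$ is ergodic, so by Furstenberg's lemma on relative unique ergodicity (see~\cite{Gl}) $\lambda$ is the product measure. Otherwise $\lambda$ projects onto the graph joining of some $H_t$. After applying $H^\tau_{-t}$ to the second coordinate, we may assume that $t=0$. The difference of the two fiber coordinates is then invariant, hence constant. So the original joining is the graph joining of some $H^\tau_t\sigma_{g'}$.

Thus $U_g$ is 2-fold simple, and $(t,g')\mapsto H^\tau_t\sigma_{g'}$ is a continuous bijective homomorphism $\R\times G_\tau\to C(U_g)$. It is therefore an isomorphism of topological groups, and it sends $(1,g)$ to $U_g$. It follows that $U_g$ has roots of all orders. It also follows that the flows with time-one map $U_g$ are exactly
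$$
(H^\tau_t\sigma_{\vartheta(t)})_{t\in\R},\quad\text{where }\vartheta\colon\R\to G_\tau\text{ is a continuous homomorphism with }\vartheta(1)=g.
$$

By Lemma~\ref{onepar}, $U_{g_\tau}$ is embeddable if and only if $\tau$ is ill-founded. This is case (b) of Theorem~\ref{main3}.

By the same lemma, $U_0=H^\tau_1$ has a unique embedding if and only if $\tau$ is well-founded. All ergodic self-joinings of $H^\tau_1$ are invariant under the flow $(H^\tau_t)$, so this mixing flow is 2-fold simple. The set of uniquely embeddable automorphisms is coanalytic, and the set of well-founded trees is complete coanalytic. Theorem~\ref{main4} follows.
\end{proof}

\end{document}
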